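\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newcommand\la{\lambda}
\newcommand\La{\Lambda}
\newcommand\ga{\gamma}
\newcommand\eps{\varepsilon}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\cC{\mathcal C}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cF{\mathcal F}
\newcommand\cP{\mathcal P}
\newcommand\tN{\tilde N}
\newcommand\tL{\tilde L}
\newcommand\tX{\tilde X}
\newcommand\tLa{\tilde\Lambda}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

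\title[Which subgroups can be quantized?]{Which subgroups of a compact Lie group can be quantized?\\ Markov traces and unitary module categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the connected closed subgroups of a compact simply connected Lie group $G$ whose restriction rules are those of a unitary module category over the quantum group $G_q$. Up to central tori, they are the symmetric subgroups of Levi subgroups, with one further series. For a semisimple symmetric subgroup of a simple group the module category is unique. This applies to the subgroups underlying the $q$-Brauer algebras.
\end{abstract}
\maketitle

\section{Introduction}

We determine which inclusions $H\subseteq G$ of compact connected Lie groups, with $G$ simply connected, have an analogue of the $q$-Brauer algebras. Our method works in all Lie types, for all connected subgroups, and at every real $q>1$.

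We begin with the example. The Brauer algebra contains the symmetric group algebra because $O(N)\subseteq U(N)$. Wenzl's $q$-Brauer algebra \cite{W1,W2} is a deformation which contains the Hecke algebra. It comes from a module category over the representations of $SU_q(N)$, in which simple objects and tensor product multiplicities are those of the classical subgroup. Any unitary module category gives towers of centralizer algebras with a Jones basic construction. Goodman and Wenzl \cite{GW} show that, for a class of such towers, the weights of the Markov trace govern semisimplicity at all parameters. Their criterion takes the tower and its weights as input. It is natural to ask which subgroups produce a tower, how many towers they produce, and what the weights are. Wenzl \cite{W3} has found a further candidate, attached to $Sp(n)\subset SU(2n+1)$.

The answer is as follows. A unitary module category with the restriction rules of $H$ exists if and only if a conjugate of $H$ has the same maximal torus and roots as a group $KZ$ of the following form. The torus $Z$ is central in a Levi subgroup of $G$, and $K$ is a symmetric subgroup of the derived group of this Levi subgroup, except that a factor $SO(2n+1)\subset SU(2n+1)$ may be replaced by $Sp(n)$. This is Theorem \ref{main}. If $G$ is simple and $H$ is semisimple, the category can have a Markov trace only when the Levi subgroup is $G$ itself. It is then unique, and its weights are given by a product formula (Theorem \ref{unique}). For $G=SU(N)$ the proper subgroups which remain are exactly the three series studied by Wenzl.

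Classifications of this kind were known for $G=SU(2)$ \cite{EO,DY}, for the trivial subgroup \cite{NY}, and for the maximal torus of $SU(N)$ \cite{Ho}. For symmetric subgroups there are constructions by Letzter's coideal subalgebras \cite{Le} and by cyclotomic Knizhnik--Zamolodchikov equations. De Commer, Neshveyev, Tuset and Yamashita conjectured that these agree \cite{DNTY1}, and proved a version over formal power series \cite{DNTY2}. Theorem \ref{unique} shows that, in the non-Hermitian case, any two unitary constructions with the classical restriction rules give equivalent module categories at each $q>1$. The semiclassical counterpart of our result is Karolinsky's classification of Poisson homogeneous spaces \cite{Ka}. We cannot use it, since our categories are given at a single value of $q$.

The proof is in Section \ref{sec:main}. We pass to a cover which has a Markov trace, and find a Weyl chamber in which the weights grow as fast as the quantum dimensions. This growth allows us to realize the simple objects as highest weight modules over an algebra with explicit relations (Theorem \ref{reconstruction}). We then factor the weights and read off the roots of $H$ from their zeros. Section \ref{sec:examples} constructs the categories that are allowed, and Section \ref{sec:explicit} proves uniqueness and gives explicit formulas. Several tools are borrowed. The direct limit in Section \ref{sec:functor} is modelled on the fiber functor of Kazhdan and Lusztig, as presented in \cite{NT}. Expectation values and their factorization along reduced words come from the theory of dynamical Weyl groups \cite{EV}. The algebras that we reach are variants of those introduced by De Commer \cite{DC} and De Commer--Matassa \cite{DM}.

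What is new is that positivity of the Markov trace forces an abstract category to be of this form, with no braiding, fiber functor or deformation assumed. The reliance on positivity is also a limitation: we say nothing about roots of unity or non-unitary categories. For general $H$ we show that a category is determined by finitely many parameters, but we do not list the values that occur.

\section{Preliminaries}

\subsection{Quantum groups}
Let $G$ be a compact simply connected Lie group with maximal torus $T$, Weyl group $W$, weight lattice $P$ and dominant weights $P_+$. Let $\alpha_i$ and $\varpi_i$, $i\in I$, be the simple roots and fundamental weights. Write $Q\supset Q_+$ for the root lattice and its positive cone, and $\rho=\sum\varpi_i$. We identify the Lie algebra of $T$ with $P\otimes\R$ by the invariant form for which short roots have squared length $2$. The \emph{height} of $\ga$ is $(\rho,\ga)$. A weight is \emph{large} if all of its coordinates are large.

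Fix $q>1$, and let $\cC$ be the category of finite dimensional unitary $U_q(\mathfrak g)$-modules of type 1; see \cite{Ja,NT}. Such a module $V=\bigoplus V[\ga]$ has operators $K_i$, equal to $q^{(\alpha_i,\ga)}$ on $V[\ga]$, and operators $e_i$ of degree $\alpha_i$ (multiples of the usual $K_i^{-1}E_i$) with
\begin{equation}\label{Urel}
e_ie_j^*-q^{(\alpha_i,\alpha_j)}e_j^*e_i=\delta_{ij}(1-K_i^{-2}),\qquad
\Delta(e_i)=e_i\otimes K_i^{-1}+1\otimes e_i .
\end{equation}
We often omit $\otimes$ between objects. Let $V_\la$ be the simple module with unit highest weight vector $v_\la$, and $\iota:V_{\la+\eta}\to V_\la V_\eta$ the isometry with $v_{\la+\eta}\mapsto v_\la\otimes v_\eta$. The number $q^{-2(\rho,\la)}\dim_qV_\la$ is at least $1$, is bounded, and converges as $\la$ becomes large.

Let $v\in V[\ga]$ and $\xi\in V[\ga]^*$. For large $\eta$ there are unique morphisms
\[
f_v:V_{\eta+\ga}\to V_\eta V,\qquad g_\xi:VV_\eta\to V_{\eta+\ga}
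\]
with $(v_\eta^*\otimes1)f_v(v_{\eta+\ga})=v$ and $v_{\eta+\ga}^*\,g_\xi(\,\cdot\otimes v_\eta)=\xi$, and all morphisms between these objects are of this form.

\begin{lemma}\label{asymp}
Let $\xi$ run over an orthonormal weight basis of $V^*$. Then $\|1-\sum_\xi g_\xi^*g_\xi\|\to0$ as $\eta$ becomes large.
\end{lemma}

\begin{proof}
Write $g_\xi^*v_{\eta+\ga}=\sum_\beta x_\beta$ with $x_\beta\in V\otimes V_\eta[\eta-\beta]$. Then $x_0=\xi^*\otimes v_\eta$ and $(1\otimes e_i)x_\beta=-(e_i\otimes K_i^{-1})x_{\beta-\alpha_i}$, where $K_i^{-1}\to0$. The inner product on $V_\eta[\eta-\beta]$, as a form on $U_q^-[-\beta]$, converges to a multiple of the Drinfeld form, which is non-degenerate. So for $\beta\ne0$ the operator $\sum e_i^*e_i$ is uniformly bounded below there, and $x_\beta\to0$ by induction. Thus the $g_\xi$ are asymptotically orthonormal.
\end{proof}

\subsection{Module categories and Markov traces}\label{sec:traces}
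A \emph{module category} $\cM$ always means a semisimple $C^*$-category with a unitary right action of $\cC$, which is not a direct sum of two such categories. By \cite{DY}, these describe the ergodic actions of $G_q$ up to Morita equivalence. Let $E:\End(MV)\to\End(M)$ be the partial trace, with $E(1)=\dim_qV$. For $\cM=\cC$ it is $1\otimes\operatorname{Tr}(K_{2\rho}^{-1}\,\cdot\,)$. The normalized partial traces are the conditional expectations in the tower $\End(M)\subseteq\End(MV)\subseteq\End(MV\bar V)\subseteq\cdots$, and they are implemented by Jones projections.

For simple $M,N$, define a positive invertible operator $\theta$ on the Hilbert space $\Hom(N,MV)$ by the equality of scalars
\[
E(fg^*)=g^*\theta(f).
\]
This \emph{modular operator} is natural in $V$ and satisfies $\theta((f\otimes1)f')=(\theta f\otimes1)\theta f'$. A \emph{Markov trace} is a family of faithful positive traces on the algebras $\End(M)$ which is compatible with $E$. It is given by \emph{weights} $d(M)>0$ for simple $M$ such that $\theta=d(N)/d(M)$ on each $\Hom(N,MV)$. Extended additively, the weights satisfy $d(MV)=d(M)\dim_qV$.

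A Markov trace need not exist, but it always does on the \emph{modular cover}. This has simple objects $(M,a)$, with $M$ simple and $a>0$, and $\Hom((N,b),(M,a)V)$ is the eigenspace of $\theta$ for the eigenvalue $b/a$. Each component of the cover is a module category with weights $d(M,a)=a$.

\subsection{Harmonic functions}
Let $\chi$ be a function from $P$ to a module over the representation ring $R(G)$. We call $\chi$ \emph{harmonic} (a coherent family, in the language of Lie theory) if
\begin{equation}\label{harm}
\chi(\la)\cdot V=\sum_\ga\dim V[\ga]\;\chi(\la+\ga)
\end{equation}
for all $\la$ and $V$. Suppose $R(G)$ acts on a complex vector space by evaluation at $z\in T_\C$. Then a harmonic function is a sum of exponentials $\la\mapsto y^\la$, $y\in Wz$, with polynomial coefficients. The coefficients are constant if $z$ has trivial stabilizer in $W$.

Given a non-empty set $\Omega\subseteq P$ with $\Omega+P_+\subseteq\Omega$, we say that a statement holds for \emph{deep} $\la$ if it holds on $\Omega+k\rho$ for some $k$.

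\begin{lemma}\label{extend}
If a function on $\Omega$ satisfies \eqref{harm}, for each $V$, for deep $\la$, then it agrees for deep $\la$ with a unique harmonic function.
\end{lemma}

\begin{proof}
The polynomial $\prod_{w\in W}(x-e^{w\rho})$ has coefficients in $R(G)$, and the extreme ones are $\pm1$. It gives a linear recurrence along the lines $\la+\mathbb Z\rho$, by which we extend the function uniquely. The difference of the two sides of \eqref{harm} satisfies the same recurrence and vanishes far out on each line. So it vanishes.
\end{proof}

The next lemma is an abstract Weyl character formula. We give the Grothendieck group $K_0(\cM)$ the inner product for which the simple objects are orthonormal. Call $\cM$ \emph{small} if $MV$ has at most $\dim V$ simple summands whenever $M$ is simple.

\begin{lemma}\label{weyl}
Let $\cM$ be small and $\chi:P\to K_0(\cM)$ harmonic. Let $X=P/\La$ be torsion free, where $\La$ contains no root. Suppose that for large $\la,\la'$ the class $\chi(\la)$ is simple, and $\chi(\la)=\chi(\la')$ if and only if $\la-\la'\in\La$. Then $\chi$ is a function on $X$, and the following hold.
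\begin{enumerate}
\item There are a finite group $W_\chi$ of affine maps of $X$, with linear parts induced by elements of $W$, and a character $\epsilon:W_\chi\to\{\pm1\}$, such that
\[
\chi\circ w=\epsilon(w)\chi,\qquad \langle\chi(\nu),\chi(\mu)\rangle=\sum_{w\in W_\chi}\epsilon(w)\,\delta_{\mu,w\nu}.
\]
\item Let $\varphi:K_0(\cM)\to\R$ be additive and positive on simple objects. If $\varphi\circ\chi$ is odd under an affine reflection $s$ of $X$, then $W_\chi$ contains a reflection whose mirror is parallel to that of $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Periodicity follows from uniqueness in Lemma \ref{extend}. On the Hilbert space completion of $K_0(\cM)\otimes\C$, each $V$ acts with norm at most $\dim V$ and with adjoint $\bar V$. The joint spectrum therefore lies in the compact part $T/W$ of $T_\C/W$. Decompose the space as a direct integral over $T/W$, and let $m$ be the lift of the measure to $T$. In almost every fiber, $\chi(\la)=\sum_z u_z(\la)z^\la$, where $z$ runs over the orbit and the $u_z$ are polynomials.

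Average the identity $\|\chi(\la)\|^2=1$ over growing boxes of large weights. By Fatou's lemma the $u_z$ are constant and $\int\|u_z\|^2dm\le1$. By dominated convergence, the mean of $\langle\chi(\la),\chi(\la+\ga)\rangle$ is $\int z^\ga\|u_z\|^2dm$. This mean is $1$ for $\ga\in\La$ and $0$ otherwise. Hence $\|u_z\|^2m$ is Haar measure on the subtorus $S$ with character group $X$.

The stabilizer $W_S$ of $S$ in $W$ acts faithfully on $S$, because $\La$ contains no root. For almost every $z\in S$ we have $Wz\cap S=W_Sz$, and $\|u_{wz}\|=\|u_z\|$ for $w\in W_S$. It follows that
\[
\langle\chi(\nu),\chi(\mu)\rangle=\sum_{w\in W_S}\int_Sz^{\mu-w\nu}\phi_w(z)\,dz,\qquad
\phi_w(z)=\frac{\langle u_{w^{-1}z},u_z\rangle}{\|u_z\|^2},\qquad|\phi_w|\le1 .
\]
Fix $w$ and $\mu-w\nu$, and let $\nu$ tend to infinity in a generic direction. The other terms tend to zero, so the Fourier coefficients of $\phi_w$ are integers. By Parseval's identity, $\phi_w=0$ or $\phi_w=\pm z^{-\ga_w}$. In the second case $u_z=\phi_w(z)u_{w^{-1}z}$, which gives $\chi(w\nu+\ga_w)=\pm\chi(\nu)$. By the displayed formula, these are all the affine maps with linear part in $W_S$ that preserve $\chi$ up to sign. So they form a group, and (1) follows.

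Suppose $\mu$ is far from the fixed sets of all $w\ne1$ in $W_\chi$. Then the values of $\chi$ near $\mu$ are distinct simple objects up to sign, and by \eqref{harm} they all have the same sign. If (2) failed, there would be such points $\mu$ within a bounded distance of the mirror of $s$. This contradicts $\varphi\chi(s\mu)=-\varphi\chi(\mu)$.
\end{proof}

\section{Module categories with the restriction rules of a subgroup}\label{sec:main}

\subsection{Axioms}
Let $H\subseteq G$ be closed and connected, with maximal torus $T_H\subseteq T$. Let $r:P\to X=P/\La$ be the restriction to the weights of $T_H$. Write $X_+$ for the dominant weights of $H$ and $W_H$ for its Weyl group, acting by the dot action. A module category $\cM$ is \emph{of type $H$} if:
\begin{enumerate}
\item its simple objects $M_\mu$ are labelled by $\mu\in X_+$;
\item the multiplicity of $M_\nu$ in $M_\mu V_\la$ is the same as for the corresponding representations of $H$ and $G$.
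\end{enumerate}
Such a category is small. Conjugating $H$ does not change the axioms, so we may compose $r$ with any element of $W$. Throughout this section $\cM$ is of type $H$, and $\Omega=r^{-1}(X_+)$.

\subsection{Cartan families}
A \emph{Cartan family} consists of simple objects $N_\la$, for $\la$ in a non-empty $P_+$-stable subset of $P$, and isometries $t=t_{\la,\eta}:N_{\la+\eta}\to N_\la V_\eta$ with
\begin{equation}\label{coass}
(t\otimes1)t=(1\otimes\iota)t .
\end{equation}
We require that $N_{\la+\eta}$ and the line $\C t_{\la,\eta}$ depend only on $N_\la$ and $\eta$. The index set is directed under the order defined by $P_+$, so every cocycle on it is a coboundary. Thus it suffices to verify \eqref{coass} up to scalars. For the same reason there is a positive function $D$, unique up to a factor, with
\[
E(t_{\la,\eta}t_{\la,\eta}^*)=D(\la+\eta)/D(\la).
\]
For $f:N_{\la+\ga}\to N_\la V$ and $\xi\in V[\ga]^*$, define the \emph{expectation value}
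\[
\eps(f,\xi)=t^*(1\otimes g_\xi)(f\otimes1)t\in\End(N_{\la+\ga+\eta})=\C .
\]

\begin{lemma}\label{expect}
Consider a Cartan family in a small module category, and fix $V$. For deep $\la$ we have $N_\la V\cong\bigoplus_\ga V[\ga]\otimes N_{\la+\ga}$, and a morphism from a simple object to $N_\la V$ is determined by its expectation values.
\end{lemma}

\begin{proof}
Write $\la=\la_0+\eta$ with $\eta$ large. For $v\in V[\ga]$ put
\[
\hat v=(t_{\la_0,\eta}^*\otimes1)(1\otimes f_v)\,t_{\la_0,\eta+\ga}:N_{\la+\ga}\to N_\la V .
\]
Let $\xi\in V[\ga']^*$. By \eqref{coass}, $t^*(1\otimes g_\xi)(\hat v\otimes1)t=t^*(1\otimes b)t$, where $b=\iota^*(1\otimes g_\xi)(f_v\otimes1)\iota$. This is a morphism between simple modules. It is zero if $\ga\ne\ga'$, and otherwise equals $\xi(v)$, as one sees on the highest weight vector. So a weight basis of $V$ gives $\dim V$ morphisms $\hat v$ which are separated by expectation values. As the category is small, they span all the multiplicity spaces.
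\end{proof}

\begin{lemma}\label{family}
After conjugating $H$, the objects $M_{r\la}$, $\la\in\Omega$, belong to a Cartan family in which each $t$ is an eigenvector of $\theta$.
\end{lemma}

\begin{proof}
Choose a generic $H$-dominant $h\in\La^\perp$, and conjugate so that $h$ is dominant for $G$. Let $I_0=\{i:\alpha_i\in\La\}$. Let $\cC_0$ be the representation category of the corresponding quantum Levi subgroup, and $\rho_0$ its Weyl vector. The weight spaces of $V_\eta$ on which $h$ is largest form a simple object $V_\eta^0$ of $\cC_0$, of $T_H$-weight $r\eta\in X_+$. The summand $M_{\mu+r\eta}$ of $M_\mu V_\eta$ has multiplicity $\dim V^0_\eta$, and $h$ is smaller on the labels of all other summands.

Keeping only these top summands, we obtain a unitary action on $\cM$ of the monoidal subcategory of $\cC_0$ spanned by the $V^0_\eta$. A one-dimensional object commutes with all others by the flip, so it acts as a fully faithful module endofunctor. Pass to the inductive limit along the one with weight $\sum_{i\notin I_0}\varpi_i$. This object becomes invertible, and the action extends to $\cC_0$. For $Y\in\cC_0$ of a single $T_H$-weight, $M_\mu Y$ is a multiple of one simple object. Let $F_\mu(Y)$ be the multiplicity space and $\theta_0$ its modular operator. Then $\dim F_\mu(Y)=\dim Y$ and $\operatorname{Tr}\theta_0=\dim_qY$. The one-dimensional objects give autoequivalences, so these data are periodic in $\mu$ under a subgroup of finite index in $X$.

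Let $Y=V^0_\eta V^0_{\eta'}$ and $\la=\eta+\eta'$. Let $a_k$ be the largest eigenvalue of $\theta_0$ on $F_{\mu+kr\la}(Y)$, and $m_k$ its multiplicity. On $F_\mu(Y^{\otimes n})$ the largest eigenvalue is $a_0\cdots a_{n-1}$, with multiplicity $m_0\cdots m_{n-1}$. It is at least $\dim_qV^0_{n\la}/\dim V^0_{n\la}$. By periodicity,
\begin{equation}\label{fekete}
a_0\cdots a_{n-1}\ge q^{2n(\rho_0,\la)}
\end{equation}
whenever $n$ is a multiple of the period. So the eigenspace meets only summands $V^0_\nu$ of $Y^{\otimes n}$ with $n\la-\nu$ bounded, each in bounded dimension. The number of these summands is polynomial in $n$. Hence all $m_k=1$.

The top line of $F_{\mu+kr\la}(Y)$ therefore belongs to a single summand $V^0_{\nu_k}$ of $Y$, and $a_0\cdots a_{n-1}$ is at most a constant times $q^{2(\rho_0,\nu_0+\dots+\nu_{n-1})}$. By \eqref{fekete} and periodicity, all $\nu_k=\la$. Thus each $F_\mu(V^0_\eta)$ has a top line, and these lines satisfy \eqref{coass} up to scalars. Finally, the unitaries $\theta^{is}$ define automorphisms of the whole structure, so they commute with $\theta_0$ and preserve the top lines.
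\end{proof}

\subsection{The branching rule of the modular cover}

\begin{proposition}\label{cover}
After conjugating $H$, the following hold with $\tLa=\La\cap\rho^\perp$ and $\tX=P/\tLa$.
\begin{enumerate}
\item The dot action of $W_H$ lifts to $\tX$, with reflections acting as reflections. A component $\tilde\cM$ of the modular cover has simple objects $\tN_\la$, $\la\in\Omega/\tLa$, lying over $M_{r\la}$. The multiplicity of $\tN_\nu$ in $\tN_\la V$ is
\begin{equation}\label{racah}
\sum_{w\in W_H}\det(w)\,m_V(\nu-w\cdot\la),
\end{equation}
where $m_V$ denotes weight multiplicity in $\tX$.
\item The weight of $\tN_\la$ is $d(\la)=\sum_{w\in W}a_wq^{2(w\rho,\la)}$, with $a_1\ne0$. This function is odd under the reflections of $W_H$, and $d(\la+\zeta)=q^{2(\rho,\zeta)}d(\la)$ for $\zeta\in\La$.
\item $\Omega+P_+\subseteq\Omega$. The object $\tN_\la V_\eta$ contains $\tN_{\la+\eta}$ once, and the labels of its other summands have smaller height.
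\end{enumerate}
In particular, $\cM$ has a Markov trace if and only if $\rho\perp\La$.
\end{proposition}

\begin{proof}
Start with the family of Lemma \ref{family}. Its lines depend only on $r\la$, so $D(\la+\zeta)=\vartheta(\zeta)D(\la)$ for a homomorphism $\vartheta:\La\to\R_{>0}$. Define $\tLa=\ker\vartheta$. The objects $(M_{r\la},D(\la))$ form a Cartan family in a component $\tilde\cM$ of the cover. By Lemmas \ref{expect} and \ref{extend}, they agree for deep $\la$ with a harmonic function $\chi$. The weight $d(\la)$ of $\chi(\la)$ is harmonic for the point $q^{2\rho}$, so $d=\sum a_wq^{2w\rho}$. Moreover $\vartheta(\zeta)=q^{2(w\rho,\zeta)}$ whenever $a_w\ne0$. Hence $\tLa$ contains no root, and Lemma \ref{weyl} applies.

By uniqueness in Lemma \ref{extend}, the image of $\chi(\la)$ in $K_0(\cM)=R(H)$ is the virtual Weyl character of $r\la$. So each $w\in W_\chi$ covers an element of $W_H$, whose determinant is $\epsilon(w)$. The homomorphism $W_\chi\to W_H$ is injective, since $\chi$ is injective on the deep part of $\Omega/\tLa$. Lemma \ref{weyl}(2), with $\varphi$ the dimension of $H$-modules, shows that each reflection of $W_H$ is covered by a reflection. Thus $W_\chi\cong W_H$. By Lemma \ref{weyl}(1), the $\tN_\la=\chi(\la)$, $\la\in\Omega/\tLa$, are distinct simple objects, their span is stable under $R(G)$, and \eqref{racah} holds.

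The set of exponents of $d$ is stable under the linear parts of $W_H$, so one exponent $w\rho$ is $H$-dominant. Conjugate $H$ so that $w=1$. This gives (1) and (2). Let a reflection of $W_H$ have linear part induced by $s\in W$. Then $\rho-s\rho$ is a non-zero element of $Q_+$, normal to the mirror and pointing to the side of $\Omega$. Hence $\Omega+P_+\subseteq\Omega$, and $w\cdot\la$ has smaller height than $\la$ for $\la\in\Omega$ and $w\neq1$. Now (3) follows from \eqref{racah}.
\end{proof}

From now on $H$ is in this position. We discard the first Cartan family. By (3), the $\tN_\la$ form a Cartan family in $\tilde\cM$, with $D=d$. Its lines are eigenspaces of $\theta$ for the eigenvalues $d(\la+\eta)/d(\la)$, which depend only on $r\la$. So it is also a Cartan family $N_\la=M_{r\la}$ in $\cM$.

\subsection{The highest weight functor}\label{sec:functor}
For $M\in\tilde\cM$, put $\cF(M)=\bigoplus_{\ga\in P}\cF(M)[\ga]$, where
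\[
\cF(M)[\ga]=\varinjlim_\kappa\Hom(\tN_{\ga+\kappa},MV_\kappa),\qquad u_\eta f=(1\otimes\iota^*)(f\otimes1)t .
\]
The transition maps $u_\eta$ are contractions. We give $\cF(M)$ the limit of the inner products. The next lemma is where the Markov trace is essential.

\begin{lemma}\label{positive}
The limit inner product is positive definite. If $\cP$ is Kostant's partition function of $G$, pushed forward to $\tX$, then
\begin{equation}\label{character}
\dim\cF(\tN_\la)[\ga]=\sum_{w\in W_H}\det(w)\,\cP(w\cdot\la-\ga).
\end{equation}
\end{lemma}

\begin{proof}
Let $M=\tN_\la$ and fix $\ga$. By \eqref{racah}, the dimensions in the direct system stabilize at the stated value. Let $\tr$ denote the normalized Markov trace. A minimal projection of $\End(MV_\kappa)$ with label $\ga+\kappa$ has trace
\[
\omega_\kappa=\frac{d(\ga+\kappa)}{d(\la)\dim_qV_\kappa},
\]
which has a positive limit because $a_1\ne0$. Let $p_\kappa$ be the central projection onto the summands of height at least $(\rho,\ga+\kappa)$. Their labels are $\ga'+\kappa$, with $\ga'$ in a fixed finite subset of $\tX$. So $\tr(p_\kappa)$ converges as well.

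The map $\Phi(x)=(1\otimes\iota^*)(x\otimes1)(1\otimes\iota)$ from $\End(MV_\kappa)$ to $\End(MV_{\kappa+\eta})$ is positive, unital and trace preserving. Let $f:\tN_{\ga+\kappa}\to MV_\kappa$ be an isometry. Proposition \ref{cover}(3) gives $\Phi(p_\kappa)p_{\kappa+\eta}=p_{\kappa+\eta}$ and $\Phi(ff^*)p_{\kappa+\eta}=(u_\eta f)(u_\eta f)^*$. Since $ff^*\le p_\kappa$,
\[
0\le\omega_\kappa-\|u_\eta f\|^2\omega_{\kappa+\eta}=\tr\big(\Phi(ff^*)(1-p_{\kappa+\eta})\big)\le\tr(p_\kappa)-\tr(p_{\kappa+\eta}).
\]
Thus $\|u_\eta f\|\to1$ as $\kappa$ becomes large, uniformly in $f$ and $\eta$.
\end{proof}

For $f:\tN_\la\to MV$ and a weight functional $\xi\in V^*$, let $[f,\xi]\in\cF(M)$ be the class of $(1\otimes g_\xi)(f\otimes1)t$. This is independent of $\eta$, because $\iota^*(g_\xi\otimes1)(1\otimes\iota)=g_\xi$. The class of $f:\tN_\la\to MV_\kappa$ is $[f,v_\kappa^*]$. For morphisms $b$ of $\cC$ we have
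\begin{equation}\label{bracket}
[(1\otimes b)f,\xi]=[f,\xi b],\qquad[(f\otimes1)t_{\la,\eta},\xi]=[f,\xi(\,\cdot\otimes v_\eta)].
\end{equation}
Conversely, these relations imply both the definition of $[f,\xi]$ and the identifications in the direct limit. So any bilinear formula that respects \eqref{bracket} defines a map on $\cF(M)$. Let $n_\la=[1,1]\in\cF(\tN_\la)[\la]$. The vectors $n_{\la+\zeta}$, $\zeta\in\tLa$, span the part of $\cF(\tN_\la)$ of greatest height.

\begin{lemma}\label{functor}
The formula $[f,\xi]\mapsto\sum_k[f,x_k^*\otimes\xi]\otimes x_k$, where $(x_k)$ is an orthonormal weight basis of $U$, defines a unitary $\cF(MU)\to\cF(M)\otimes U$. These maps are natural and associative. There are natural operators $e_i$ on $\cF$, of degree $\alpha_i$, which act on $\cF(MU)$ as $e_i\otimes K_i^{-1}+1\otimes e_i$.
\end{lemma}

\begin{proof}
Call the map $\phi$. It respects \eqref{bracket}, and it is evidently natural and associative. It is surjective, as one sees by composing $f$ with a coevaluation $\C\to U\bar U$. By Lemma \ref{asymp},
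\begin{equation}\label{parseval}
\sum_\xi\|[f,\xi]\|^2=\|f\|^2
\end{equation}
when $\xi$ runs over an orthonormal weight basis. So the image of the class of $f$ has norm at most $\|f\|$, and in the limit $\phi$ is a contraction. Applying \eqref{parseval} to both $MU$ and $M$ gives $\sum_\xi\|\phi[f,\xi]\|^2=\sum_\xi\|[f,\xi]\|^2$. Hence $\phi$ is isometric.

Define $e_i[f,\xi]=-[f,\xi K_ie_i]$. This respects \eqref{bracket}, because $K_ie_i$ commutes with $v\mapsto v\otimes v_\eta$. Under $\phi$ we have $[f,\xi]=(1\otimes\xi)\cF(f)n_\la$. So $e_i$ is the unique operator on $\cF(M)$ such that $e_i\otimes K_i^{-1}+1\otimes e_i$ kills all the vectors $\cF(f)n_\la$. On $\cF(M)\otimes U$, the operator $e_i\otimes K_i^{-1}+1\otimes e_i$ has this property by coassociativity.
\end{proof}

Note that $\cF(t)n_{\la+\eta}=n_\la\otimes v_\eta$, and therefore $\eps(f,\xi)=\langle n_\la,[f,\xi]\rangle$ for $f:\tN_{\la+\ga}\to\tN_\la V$.

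The same definitions apply to $M\in\cM$, with $N_\la$ in place of $\tN_\la$. The result is the direct sum of the spaces $\cF(\tN)$ over all $\tN$ lying over $M$. For $\zeta\in\La$ we have $N_{\la+\zeta}=N_\la$ and $t_{\la+\zeta,\eta}=z(\la)^{-1}z(\la+\eta)t_{\la,\eta}$, with a unimodular function $z$ which is unique up to a factor. Regarding $f:N_\la\to MV$ as a morphism from $N_{\la+\zeta}$ and multiplying by $z(\la)$, we obtain a natural unitary $Z_\zeta$ of degree $\zeta$. It commutes with the $e_i$, and acts on $\cF(MU)$ as $Z_\zeta\otimes1$. There is a unimodular $2$-cocycle $\psi$ on $\La$ with
\begin{equation}\label{Zrel}
Z_\zeta Z_{\zeta'}=\psi(\zeta,\zeta')Z_{\zeta+\zeta'},\qquad Z_\zeta e_i=e_iZ_\zeta .
\end{equation}

\begin{lemma}\label{relations}
There are a subset $J\subseteq I$, a diagram automorphism $\tau$ of $J$ with $\tau^2=1$, and numbers $c_{ij}$, non-zero exactly when $i\in J$ and $j=\tau i$, such that
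\begin{gather}
\alpha_i-\alpha_{\tau i}\in\tLa,\qquad\alpha_i+\alpha_{\tau i}\perp\La\qquad(i\in J),\label{tau}\\
e_ie_j^*-q^{(\alpha_i,\alpha_j)}e_j^*e_i=\delta_{ij}-c_{ij}Z_{\alpha_i-\alpha_j}K_i^{-1}K_j^{-1}.\label{erel}
\end{gather}
\end{lemma}

\begin{proof}
Put $C_{ij}=\delta_{ij}-e_ie_j^*+q^{(\alpha_i,\alpha_j)}e_j^*e_i$, so that $C_{ij}^*=C_{ji}$. Expanding and using \eqref{Urel}, we find that $C_{ij}$ acts on $\cF(M)\otimes V$ as $C_{ij}\otimes K_i^{-1}K_j^{-1}$. Since $[f,\xi]=(1\otimes\xi)\cF(f)n_\la$, it is determined by its values on the $n_\la$.

Suppose $\alpha_i-\alpha_j\notin\tLa$. We may assume that this vector has non-negative height. Then $C_{ij}n_\la=0$, so $C_{ij}=0$. Otherwise, $B=Z_{\alpha_i-\alpha_j}^{-1}C_{ij}K_iK_j$ is natural of degree zero and acts as $B\otimes1$ on tensor products. It has the same eigenvalue on $n_\la$ and $n_{\la+\eta}$, so it is a scalar $c_{ij}$.

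Each $Z_\zeta$ commutes with $C_{ij}$. If $c_{ij}\ne0$, comparing absolute values gives $(\alpha_i+\alpha_j,\zeta)=0$. So $\alpha_j$ is the image of $\alpha_i$ under the orthogonal involution which is $-1$ on $\La$ and $1$ on $\La^\perp$. This defines $\tau$.
\end{proof}

\subsection{Reconstruction theorem}
Consider $P$-graded inner product spaces with adjointable operators $e_i$ and unitaries $Z_\zeta$ satisfying \eqref{Zrel} and \eqref{erel}. They can be tensored with objects of $\cC$ by the formulas above. A vector is \emph{singular} if it is killed by all $e_i$. If such a module is generated by a singular unit vector of weight $\la$, the relations determine all inner products. So it is unique, and we call it $L(\la)$. Its singular vectors are spanned by the images of the generator under the $Z_\zeta$. Thus $\Hom(L(\la),L(\la'))$ is $\C$ if $r\la=r\la'$, and zero otherwise.

\begin{theorem}\label{reconstruction}
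Let $\cM$ be of type $H$. Then $\cF(M_{r\la})\cong L(\la)$ for all $\la\in\Omega$. Thus $\cM$ is unitarily equivalent, as a module category, to the category of finite direct sums of these modules. In particular it is determined by $\psi$ and $(c_{ij})$.
\end{theorem}

\begin{proof}
Define $\tL(\la)$ in the same way as $L(\la)$, using only the $Z_\zeta$ with $\zeta\in\tLa$. Then $n_\la$ generates a copy of $\tL(\la)$ in $\cF(\tN_\la)$, and we must show that this is everything.

A module $\tL(\la)\otimes V$ has finite dimensional weight spaces, and its heights are bounded above. So it is a direct sum of modules $\tL(\nu)$. A singular vector in it is determined by its component of top height in the first factor. If $V=V_\kappa$, it is also determined by its component in $\tL(\la)\otimes v_\kappa$. By the first remark, the $\tL(\la)$, $\la\in\Omega$, generate a small module category $\cN$. Its simple objects form a Cartan family, and all its morphisms $\tL(\nu)\to\tL(\la)V$ are determined by expectation values. Let $D$ be the function attached to this family.

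We claim that $\tL(\la)$ and $\cF(\tN_\la)$ agree within any fixed distance of the top height when $\la$ is deep. Fix a large $\kappa$. For deep $\la$ and $\ga$ in this range, both $\cF(\tN_\la)[\ga]$ and $\Hom(\tN_{\ga+\kappa},\tN_\la V_\kappa)$ have dimension $\cP(\la-\ga)$. Suppose that the class of $f$ is orthogonal to $\tL(\la)$. Applying the $e_i$, we see that every $[f,\xi]$ is orthogonal to $\tL(\la)$. So all expectation values of $f$ vanish, and $f=0$ by Lemma \ref{expect}. This proves the claim.

Evaluating $E(tt^*)$ on $n_\la$, for fundamental $\eta$, we deduce that $D=d$ for deep $\la$, after scaling. An eigenvector $\tL(\nu)\to\tL(\la)V$ of $\theta$ has a non-zero expectation value, so its eigenvalue is $D(\nu)/D(\la)$. Hence $D$ gives a Markov trace on $\cN$.

By Lemmas \ref{expect} and \ref{extend}, the classes of the $\tL(\la)$ agree for deep $\la$ with a harmonic function $\chi'$, and $D\circ\chi'=d$. Let $s\in W_H$ be a reflection. By Lemma \ref{weyl}(2), $W_{\chi'}$ contains a reflection $s'$ with parallel mirror. The translation $ss'$ preserves $d$ up to sign. Since $a_1\ne0$ and the normal to the mirror has non-zero height, $s=s'$. So $W_H\subseteq W_{\chi'}$. Equality holds, because $\chi'$ takes distinct simple values deep inside a chamber of $W_H$. Therefore $\cN$ also has the branching rule \eqref{racah}, with simple objects $\chi'(\la)$, $\la\in\Omega/\tLa$.

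For deep $\la$ and large $\kappa$, the multiplicity of $\tL(\ga+\kappa)$ in $\tL(\la)V_\kappa$ is now $\dim\cF(\tN_\la)[\ga]$. It is at most $\dim\tL(\la)[\ga]$. So $\cF(\tN_\la)=\tL(\la)$ for deep $\la$, and $\cF$ maps $\tilde\cM$ into $\cN$. The harmonic functions $\cF\circ\chi$ and $\chi'$ agree for deep $\la$, hence everywhere. Thus $\cF(\tN_\la)$ is simple for all $\la\in\Omega$.
\end{proof}

\subsection{Determining the weights}
For a $\tau$-orbit $O\subseteq J$, let $\alpha_O$ be the sum of the positive roots supported on $O$. It equals $\alpha_i$, $\alpha_i+\alpha_{\tau i}$ or $2(\alpha_i+\alpha_{\tau i})$, according as $O$ has type $A_1$, $A_1\times A_1$ or $A_2$. We use the standard facts on folding; see \cite{FSS}. The $\alpha_O$ are the simple roots of a reduced root system $\Sigma$. Its Weyl group is $W_J^\tau$, its Weyl vector is the Weyl vector $\rho_J$ of $J$, and its roots span the same lines as the vectors $\alpha+\tau\alpha$ for roots $\alpha$ of $J$. By \eqref{tau}, $\Sigma\subset\La^\perp$.

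\begin{proposition}\label{weights}
There is a homomorphism $\beta\mapsto x^\beta$ from $\mathbb Z\Sigma$ to $\R^\times$ such that
\[
d(\la)=a_1q^{2(\rho,\la)}\prod_{\beta\in\Sigma_+}\big(1-x^\beta q^{-2(\beta,\la)}\big).
\]
If $\tau i=i$, then $x^{\alpha_i}=c_{ii}q^{-(\alpha_i,\alpha_i)}$. If $|O|=2$, then $\alpha_O$ is proportional to a simple root of $H$. The roots of $H$ span the same lines as the $\beta\in\Sigma$ with $x^\beta>0$.
\end{proposition}

\begin{proof}
\emph{Step 1: the exponents.} Let $\eta\in P_+$ be orthogonal to the roots of $J$. Shifting the grading by $\eta$ preserves \eqref{erel} and commutes with tensoring. So $d(\,\cdot+\eta)$ is proportional to $d$. Hence every exponent $w\rho$ of $d$ has $w\in W_J$. Since $w\rho-\rho\perp\La$, in fact $w\in W_J^\tau$.

\emph{Step 2: factorization.} Call a closed Weyl chamber of $G$ admissible if its interior meets $\tLa^\perp$. Let $\ga\in P$ lie in such a chamber, and let $V$ be the simple module with extremal weight $\ga$. No other weight of $V$ is congruent to $\ga$ modulo $\tLa$. So for deep $\la$ there is an isometry $f:\tN_{\la+\ga}\to\tN_\la V$, unique up to a scalar. Put $\Gamma_\ga(\la)=|\eps(f,\xi)|^2$, where $\xi\in V[\ga]^*$ has norm one. This is non-zero by Lemma \ref{expect}. If $\ga,\ga'$ lie in the same admissible chamber, then $\ga+\ga'$ occurs once in the tensor product of the two modules, whence $\Gamma_{\ga+\ga'}(\la)=\Gamma_\ga(\la)\Gamma_{\ga'}(\la+\ga)$. With the notation $\partial_\ga g(\la)=g(\la+\ga)/g(\la)$, it follows that
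\[
\partial_\ga\Gamma_{\ga'}=\partial_{\ga'}\Gamma_\ga .
\]
For dominant $\ga$ we have $\Gamma_\ga=1$. For antidominant $\ga$, evaluate $E(ff^*)=\partial_\ga d(\la)$ on $n_\la$. Only the lowest weight of $V$ contributes, so $\Gamma_\ga=q^{2(\rho,\ga)}\partial_\ga d$.

Walk in $\tLa^\perp$ from the dominant to the antidominant chamber, crossing the distinct restricted root hyperplanes $\Pi_1,\dots,\Pi_m$ one at a time. Let $C_0,\dots,C_m$ be the admissible chambers visited. Choose generic weights $\ga_k\in C_{k-1}\cap C_k\cap\Pi_k$ and $\ga_{m+1}\in C_m$. Repeated use of the last display gives
\begin{equation}\label{gallery}
\partial_{\ga_{k+1}}\cdots\partial_{\ga_{m+1}}\Gamma_\ga=\partial_\ga\partial_{\ga_{k+1}}\cdots\partial_{\ga_{m+1}}d\qquad(\ga\in C_k).
\end{equation}
Regard $d$ as a Laurent polynomial, and let $\pi$ be an irreducible factor. Translation by $\ga$ fixes $\pi$ up to a scalar exactly when $\ga$ is orthogonal to the edges of its Newton polytope. So the divisors supported on translates of $\pi$ form the group ring of a lattice, which is a domain. For $k=0$ the left side of \eqref{gallery} is $1$. Hence one of the generic weights on the right fixes $\pi$, and the Newton polytope of $\pi$ is a segment normal to some $\Pi_k$. By Step 1 this segment lies in the span of $\Sigma$, and so it is parallel to an element of $\Sigma$.

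Collect the factors with the same direction. Each of the resulting products is, up to a monomial, the part of $d$ supported on an edge of its Newton polytope. The exponents of $d$ lie on a sphere, so this is a binomial. Therefore
\begin{equation}\label{binomials}
d=a_1q^{2\rho}\prod_k(1-x_kq^{-2\beta_k}),
\end{equation}
where $x_k\in\R^\times$, and the $\beta_k$ are positive multiples of distinct elements of $\Sigma_+$.

\emph{Step 3: the simple factors.} Let $\tau i=i$, and put $h(\la)=\|e_i^*n_\la\|^2=1-c_{ii}q^{-2(\alpha_i,\la)}$. Take $\Pi_1=\alpha_i^\perp$ and $\ga=\varpi_i-\alpha_i\in C_1$. The singular combination of $n_\la\otimes e_i^*v_{\varpi_i}$ and $e_i^*n_\la\otimes v_{\varpi_i}$ gives
\[
\Gamma_\ga(\la)=q^{-(\alpha_i,\alpha_i)}\,h(\la)/h(\la+\varpi_i).
\]
None of the weights in \eqref{gallery} for $k=1$ is orthogonal to $\alpha_i$. Comparing divisors, we see that $h(\,\cdot+\varpi_i)$ divides $d$.

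Let $O=\{i,j\}$ with $i\ne j$. The vectors $e_i^*n_\la$ and $e_j^*Z_{\alpha_i-\alpha_j}^{-1}n_\la$ have Gram determinant
\begin{equation}\label{gram}
1-|c_{ij}|^2q^{-2(\alpha_i+\alpha_j,\la)}.
\end{equation}
So $\alpha_O$ is bounded below on $X_+$. It vanishes on the elements $r\varpi_k\in X_+$, $k\notin O$, which span a hyperplane. Hence it is proportional to a simple root of $H$, and $d$ vanishes on the corresponding mirror.

In both cases \eqref{binomials} has a factor in the direction of $\alpha_O$. This direction is an extreme ray, so Step 1 shows that the exponent is $\alpha_O$ itself. Let $x^{\alpha_O}$ be its coefficient.

\emph{Step 4: the other factors.} Let $d'$ be the product in the statement. By the Weyl denominator formula, its exponents also lie in $W_J^\tau\rho$. If $d\ne d'$, choose $\beta$ of least height for which the binomials of $d$ and $d'$ with exponent $\beta$ differ, one being possibly absent. Then $\rho-\beta$ is an exponent of $d-d'$, so it has the same length as $\rho$. Hence $\beta=\rho-s_{\beta'}\rho=m\beta'$, with $\beta'\in\Sigma_+$ and $m$ a positive integer. If $m=1$, then $\beta$ is simple, contrary to the definition of $x$. If $m>1$, then $\beta$ occurs among the $\beta_k$, and so does $\beta'$ by minimality. This is impossible, and $d=d'$.

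\emph{Step 5: the zeros.} The real zero set of $d$ consists of one hyperplane for each $\beta\in\Sigma_+$ with $x^\beta>0$, and $d$ changes sign across each of them. This set is stable under $W_H$ and contains the mirrors. Any further hyperplane would have a translate under $W_H$ passing through the deep part of $\Omega$, where $d$ is positive. So there is none.
\end{proof}

\subsection{Existence theorem -- necessary condition}
For $J\subseteq I$, let $G_J$ be the semisimple subgroup with simple roots $J$. It is simply connected.

\begin{definition}
A subgroup of $G$ is \emph{Levi-symmetric} if it has the form $KZ$, where $Z\subseteq T$ is a torus centralizing some $G_J$, and $K$ is obtained from the fixed point group of an automorphism $\sigma$ of $G_J$ with $\sigma^2=1$ by replacing any number of factors $SO(2n+1)\subset SU(2n+1)$ by $Sp(n)$. We require $\sigma$ to preserve the invariant form. Two connected subgroups are \emph{equivalent} if, after conjugation, they have the same maximal torus and the same roots.
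\end{definition}

Equivalent subgroups have the same restriction rules.

\begin{theorem}\label{necessary}
If there is a module category of type $H$, then $H$ is equivalent to a Levi-symmetric subgroup, with the set $J$ of Lemma \ref{relations}.
\end{theorem}

\begin{proof}
By \eqref{tau}, $\La^\perp$ is the sum of $\R\Sigma$ and a rational subspace orthogonal to the roots of $J$. The latter is the Lie algebra of a torus $Z$. Define $\sigma$ on the Chevalley generators of $G_J$: it permutes them by $\tau$, and multiplies those with $\tau i=i$ by the sign of $c_{ii}$. The fixed point group $K$ has maximal torus with Lie algebra $\R\Sigma$. Its roots are the restrictions of the roots moved by $\tau$, and of the fixed roots on whose root spaces $\sigma=1$; see \cite[Ch.~VI]{Kn}.

We have $x^{\alpha_O}>0$ when $|O|=2$. An element of $\Sigma$ coming from a root moved by $\tau$ has even coefficients at the fixed nodes, so $x$ is positive on it. Outside the components of type $A_{2n}$ reversed by $\tau$, the automorphism $\sigma$ acts on a fixed root space $\mathfrak g_\beta$ by the sign of $x^\beta$. In those components, every element of $\Sigma$ comes from a root moved by $\tau$. By Proposition \ref{weights}, $H$ and $KZ$ therefore have the same maximal torus and the same root lines.

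It remains to compare lengths. Let $\beta$ be a simple root of $H$. By \eqref{character} and Theorem \ref{reconstruction}, its lift $-s_\beta\cdot0\in\tX$ lies in the image of $Q_+$. It is orthogonal to $\rho-\rho_J$. So it is an integer combination of the $\bar\alpha_i=(\alpha_i+\alpha_{\tau i})/2$, $i\in J$, and $\beta$ is conjugate under $W_J^\tau$ to $m\bar\alpha_i$ for a positive integer $m$. The coroot of $m\bar\alpha_i$ must be integral on $P$. Its value on $\varpi_i$ is $2/m$ if $i$ and $\tau i$ are adjacent, and $1/m$ otherwise. So $m=1$, except that $m=2$ is possible in a reversed component of type $A_{2n}$. There the two possibilities give the roots of $SO(2n+1)$ and of $Sp(n)$.
\end{proof}

\section{Examples}\label{sec:examples}

We now construct a module category for each Levi-symmetric subgroup.

\subsection{Symmetric subgroups}
Let $K$ be the fixed point group of an involution $\sigma$ of $G$, with Lie algebra $\mathfrak k$. We use two published results. First, $\cC$ is unitarily equivalent to the category of $G$-modules with Drinfeld's associator at $\hbar=\log q/\pi i$ \cite[Ch.~4]{NT}. Second, the monodromy of the $2$-cyclotomic Knizhnik--Zamolodchikov equation gives a unitary action of the latter category on the finite dimensional unitary $\mathfrak k$-modules, with the usual tensor product \cite{DNTY1}. Both associators are built from $\sigma$-invariant tensors. The component containing the trivial $\mathfrak k$-module is a module category of type $K$.

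\subsection{The subgroup $Sp(n)\subset SU(2n+1)$}
The subgroups $SO(2n+1)$ and $Sp(n)$ of $SU(2n+1)$ can be given the same maximal torus and Weyl group. Let $\omega=(\frac12,\dots,\frac12)$. By Weyl's formula, the character of $\mathfrak{so}(2n+1)$ with highest weight $\mu+\omega$ is the product of the spin character and the character of $Sp(n)$ with highest weight $\mu$.

\begin{proposition}\label{spin}
The component of spinor modules for $\mathfrak{so}(2n+1)\subset\mathfrak{su}(2n+1)$ is of type $Sp(n)$, and it has a Markov trace.
\end{proposition}

\begin{proof}
The first assertion follows from the character identity. Put $H=Sp(n)$ in the position of Proposition \ref{cover}. The vector representation $V$ has exactly one weight $\zeta$ in $\La$. For deep $M$, the operator $\theta$ equals $q^{2(\rho,\zeta)}$ on $\Hom(M,MV)$ and $q^{-2(\rho,\zeta)}$ on $\Hom(M,M\bar V)$. The automorphism $\sigma$ preserves the structure, fixes $M$, and exchanges $V$ and $\bar V$. So $(\rho,\zeta)=0$.

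Now $V$ restricts to $H$ as $\C^{2n}\oplus\C$. If $J\ne I$, Theorem \ref{necessary} gives $G_J=SU(2n)$, and $\zeta$ is the highest or the lowest weight of $V$. These have non-zero height. So $J=I$, and $\rho=\rho_J\perp\La$.
\end{proof}

\subsection{Existence theorem -- necessary and sufficient condition}

\begin{theorem}\label{main}
Let $G$ be a compact simply connected Lie group, $H$ a connected closed subgroup, and $q>1$. A unitary module category over $\cC$ with the restriction rules of $H$ exists if and only if $H$ is equivalent to a Levi-symmetric subgroup.
\end{theorem}

\begin{proof}
Necessity is Theorem \ref{necessary}. Conversely, let $H=KZ$. Restriction is a unitary tensor functor from $\cC$ to the representations of the product of $Z$ and the quantum group of $G_J$. The simple factors of the latter have parameter $q$, $q^2$ or $q^3$, and factors exchanged by $\sigma$ have the same parameter. Take the product of the categories constructed above, one for each $\sigma$-orbit of factors, with the representation category of $Z$. (A factor on which $\sigma=1$ acts on its own representations.) Pull the action back to $\cC$. The component of the object labelled by $0$ is of type $H$.
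\end{proof}

\section{Explicit weights and uniqueness}\label{sec:explicit}

\subsection{Semisimple subgroups}
Here we count $G$ itself as a symmetric subgroup. Let $\rho_H$ be the Weyl vector of $H$.

\begin{theorem}\label{unique}
Let $G$ be simple and $H$ semisimple.
\begin{enumerate}
\item A module category of type $H$ with a Markov trace exists if and only if $H$ is equivalent to a symmetric subgroup or to $Sp(n)\subset SU(2n+1)$.
\item Such a category is unique up to a unitary equivalence preserving labels. Its weights, normalized by $d(M_0)=1$, are
\begin{equation}\label{formula}
d(M_\mu)=\prod_{\beta\in\Sigma_+}\frac{q^{(\beta,\mu+\rho_H)}-\epsilon_\beta\,q^{-(\beta,\mu+\rho_H)}}{q^{(\beta,\rho_H)}-\epsilon_\beta\,q^{-(\beta,\rho_H)}},
\end{equation}
where $\epsilon_\beta=1$ if $\beta$ is proportional to a root of $H$, and $\epsilon_\beta=-1$ otherwise.
\item If $H$ has finite centralizer in $G$, in particular if $H$ is symmetric, then every module category of type $H$ has a Markov trace.
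\end{enumerate}
\end{theorem}

\begin{proof}
Since the roots of $H$ span $\La^\perp$, we have $\La^\perp=\R\Sigma$. This contains $\rho$ exactly when $J=I$. So a Markov trace exists if and only if $J=I$. If $J\ne I$, then by Theorem \ref{necessary} the adjoint representation of $G$ has a non-zero $H$-invariant vector. This proves (3), and with Section \ref{sec:examples} it proves (1).

Let $J=I$. Then $\La^\perp$ is the fixed space of $\tau$, and by Proposition \ref{weights} every element of $W\rho\cap\La^\perp=W^\tau\rho$ is an exponent of $d$. So for any two categories with Markov traces we can use the same position of $H$, and hence the same $\tau$. The zeros of $d$ give $|x^\beta|=q^{-2(\beta,\rho_H)}$ when $\epsilon_\beta=1$. These $\beta$ span, so $x^\beta=\epsilon_\beta q^{-2(\beta,\rho_H)}$ for all $\beta\in\Sigma$. This proves \eqref{formula} and determines the $c_{ii}$.

By \eqref{Zrel} and \eqref{erel}, each $Z_{\alpha_i-\alpha_{\tau i}}$ commutes with all $Z_\zeta$. The vectors $\alpha_i-\alpha_{\tau i}$ span $\La\cap Q$. The group $\La/(\La\cap Q)$ is cyclic: it embeds in $P/Q$, and in type $D$ the lattice $\La$ has rank at most one. So all $Z_\zeta$ commute. Rescaling them, we may assume that $\psi=1$ and that $c=c_{ij}>0$ for each orbit $\{i,j\}$ of size two.

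It remains to determine $c$. By Proposition \ref{weights}, $\bar\alpha_i$ or $2\bar\alpha_i$ is a simple root of $H$. In the first case, \eqref{character} shows that \eqref{gram} vanishes at $\la=0$, so $c=1$. In the second case, suppress the central unitary $Z_{\alpha_i-\alpha_j}$ and write $y_k=e_k^*$. By \eqref{character}, the vectors $y_in_0$, $y_jn_0$ are independent, while the four vectors $y_ky_ln_0$ with $k,l\in\{i,j\}$ are dependent. From \eqref{erel},
\begin{align*}
e_i(y_i^2\pm y_j^2)n_0&=(q+q^{-1})(qy_i\mp cy_j)n_0,\\
e_i(y_iy_j\pm y_jy_i)n_0&=(q\pm1)(-qcy_i+q^{-1}y_j)n_0 .
\end{align*}
By the symmetry in $i$ and $j$, the right sides are proportional for one choice of sign. Hence $c^2=q^{-1}$. Uniqueness now follows from Theorem \ref{reconstruction}.
\end{proof}

\begin{example}
The subgroups $G_2\subset Spin(7)$, $G_2\subset Spin(8)$ and $SU(3)\subset G_2$, and the irreducible $SU(2)$ in $SU(N)$ for $N\ge4$, have finite centralizers and are not equivalent to symmetric subgroups. So their restriction rules are not realized by any unitary module category, for any $q>1$.
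\end{example}

\subsection{$q$-Brauer algebras}
Write $[k]=(q^k-q^{-k})/(q-q^{-1})$.

\begin{corollary}
Let $H$ be a proper connected semisimple subgroup of $SU(N)$, $N\ge3$. There is a module category of type $H$ with a Markov trace if and only if $H$ is equivalent to one of the groups below. The category is unique, and $d(M_\mu)$ is proportional to
\[
\prod_{1\le i<j\le n}[l_i-l_j][l_i+l_j]\ \prod_{i=1}^n b(l_i),
\]
with the following data.
\[
\begin{array}{c|c|c|c}
H&N&l_i&b(l)\\ \hline
SO(2n)&2n&\mu_i+n-i&q^l+q^{-l}\\
SO(2n+1)&2n+1&\mu_i+n+\frac12-i&[2l]\\
Sp(n)&2n&\mu_i+n+1-i&[l]\\
Sp(n)&2n+1&\mu_i+n+1-i&[2l]
\end{array}
\]
\end{corollary}

\begin{proof}
The proper semisimple symmetric subgroups of $SU(N)$ are $SO(N)$ and $Sp(N/2)$. The system $\Sigma$ has type $B_n$ for $N=2n$ and type $C_n$ for $N=2n+1$. Apply Theorem \ref{unique}.
\end{proof}

The first three rows are the connected groups underlying the $q$-Brauer algebras; compare the hook formulas for their weights in \cite{W2} and \cite[Section 5.3]{GW}. The last row is the inclusion considered in \cite{W3}. For these four inclusions the restriction rules determine the towers $\End(M_\mu V^{\otimes k})$ with a positive Markov trace, together with their Hecke subalgebras, and no other proper semisimple subgroup of $SU(N)$ has such towers.

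\end{document}
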